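\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}

\title[Linear response for piecewise expanding maps]
{Linear response for typical piecewise expanding maps in dimension two and higher}
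\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a mixing piecewise expanding map in $\R^d$ whose expansion dominates its complexity, and let $\mu$ be its absolutely continuous invariant measure. For $d=1$ it is known that $\mu$ is typically not a differentiable function of $f$. We prove that the opposite holds for every $d\ge2$. Almost every member of a transversal family has linear response to all smooth perturbations, and the linear response formula converges exponentially fast. The response lies locally in $W^{1,p}$ for all $p<\infty$, and it is $C^{1+\alpha}$ in the sense of Whitney outside sets of small measure. We obtain linear response along almost every smooth deformation of an arbitrary map of this class, for almost every piecewise affine map in it, and for almost every sufficiently expanding map $x\mapsto Ax+b \bmod \Z^d$.
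\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The orbits of a chaotic system cannot be predicted, but their long time averages can, and one expects these averages to react smoothly to a small change of the system. This property is called linear response. It was proved by D. Ruelle \cite{R1} for hyperbolic attractors and by D. Dolgopyat \cite{Do} for a class of partially hyperbolic maps. In the presence of bifurcations, however, the averages may be fractal functions of the parameters (see the survey \cite{B2}).

Piecewise expanding maps are the simplest systems in which the two possibilities compete. Under standard assumptions such a map has an absolutely continuous invariant measure (a.c.i.m.) $\mu=\rho\,dx$ with $\rho$ of bounded variation \cite{LY,GB,Cw}. Given a family $f_t$ and an observable $\phi$, the question is whether
$$R_\phi(t)=\int\phi\,d\mu_t$$
is differentiable.

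On the interval the typical answer is negative. G. Keller \cite{Ke} obtained the modulus of continuity $|t\log|t||$. For piecewise expanding unimodal maps (PEUMs), $\rho$ is the sum of a regular function and of jumps placed on the critical orbit \cite{B1}. F. Contreras and D. Dolgopyat \cite{CD}, whose paper is our starting point, showed that in spite of the jumps $\rho$ has Taylor expansions outside a set of Hausdorff dimension zero. The dependence on parameters is much worse. A perturbation displaces the jumps, so to first order it creates point masses, and the dynamics never spreads them out. V. Baladi and D. Smania \cite{BS} proved linear response for perturbations tangent to the topological class. For transversal families, A. de Lima and D. Smania \cite{dLS} proved that $R_\phi$ is not Lipschitz on any set of positive measure if $\phi$ has nonzero asymptotic variance (see also \cite{Co}).

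In dimension $d\ge2$ the jumps lie on hypersurfaces, which might spread out. That higher dimension could restore linear response has been suggested in several forms. Ruelle \cite{R2} argued for it for diffeomorphisms with tangencies. C. Wormell \cite{Wo} derived the convergence of the response formula for Lozi maps from a conjectural conditional mixing property. The closest result to ours is due to G. Canestrari \cite{Ca}, who describes the general problem for discontinuous systems as open. He proves linear response for discontinuous perturbations of a planar map with a smooth invariant density, assuming that certain measures on curves mix, and he verifies this for a perturbation of the cat map. That example has a contracting direction, which makes unstable curves equidistribute. An expanding map has no such direction, and hypersurfaces need not equidistribute at all. As far as we know, the general results available for expanding maps with $d\ge2$ give only moduli of continuity \cite{KL,AE}.

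We show that linear response is typical in every dimension $d\ge2$. We work with \emph{admissible} maps, that is, mixing piecewise $C^3$ expanding maps which satisfy the usual condition that expansion dominates complexity.\footnote{Admissible maps and transversal families are defined in Section \ref{Prelim}.} They may be continuous or not. No Markov property, conformality or domination is assumed.

\begin{definition}\label{DefLR}
An admissible map $f$ has \emph{linear response} if the following holds for every $C^3$ family $f_t$, $t\in\R^m$, with $f_0=f$, in which both the branches and their domains may vary. There are $C,\alpha>0$ such that for every Lipschitz $\phi$ the derivatives
$$\kappa_n=D_t\big|_{t=0}\int\phi\circ f^n\circ f_t\,d\mu\qquad(n\ge0)$$
exist, $\|\kappa_n\|\le Ce^{-\alpha n}\|\phi\|_{\Lip}$, and for small $t$
\begin{equation}\label{LRF}
\Big|R_\phi(t)-R_\phi(0)-\sum_{n=0}^\infty\kappa_n(t)\Big|\le C\|\phi\|_{\Lip}|t|^{1+\alpha}.
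\end{equation}
\end{definition}

If $f$ is Lipschitz and $f_t=(\id+tX)\circ f$, then $\kappa_n=\int D(\phi\circ f^n)X\,d\mu$, so \eqref{LRF} is Ruelle's formula.

Our main results are the following three theorems. Transversality means, roughly, that two typical points of the singular set can be moved independently by the parameters.

\begin{theorem}\label{ThMain}
Let $d\ge2$ and let $f_\omega$ be a transversal family of admissible maps. Let $\phi$ be Lipschitz.
\begin{itemize}
\item[(A)] For almost every $\omega$ the map $f_\omega$ has linear response.
\item[(B)] $R_\phi\in W^{1,p}_{\rm loc}$ for every $p<\infty$.
\item[(C)] Every parameter has a neighborhood in which, for some $\alpha>0$, the function $R_\phi$ agrees with a $C^{1+\alpha}$ function outside a set of arbitrarily small measure.
\end{itemize}
\end{theorem}

\begin{theorem}\label{ThEx}
For $d\ge2$ the following families are transversal on their open sets of admissible parameters.
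\begin{itemize}
\item[(A)] The family $(t,g)\mapsto f_t^g$. Here $f_t$ is a single admissible map, or any family of such maps with a fixed partition, $g$ is an invertible affine map, and $f_t^g$ is obtained by conjugating each branch by $g$. Up to conjugacy, this moves the partition by $g$ and keeps the branches.
\item[(B)] The family of all piecewise affine maps with a given partition.
\item[(C)] The family $y\mapsto A\{y\}+b$, after removal of a closed null set of matrices $A$. Here $\{y\}$ is the vector of fractional parts. These maps are affinely conjugate to $x\mapsto Ax+b\bmod\Z^d$, and they are admissible whenever $\|A^{-1}\|$ is smaller than a constant depending only on $d$.
\end{itemize}
\end{theorem}

For $d=1$ the family in (C) is the standard model of fractal transport coefficients \cite{KHK}.

The third theorem concerns one-parameter deformations of an arbitrary map, of a kind which preserves continuity. Fix an integer $\nu>d+3$ and a number $\ell_0$ larger than the diameter of the phase space. With independent standard Gaussian vectors $g_k,g_k'\in\R^d$, put
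\begin{equation}\label{Field}
X(x)=\sum_{k\in\Z^d}(1+|k|)^{-\nu}\big(g_k\cos(k\cdot x/\ell_0)+g_k'\sin(k\cdot x/\ell_0)\big).
\end{equation}
This vector field is almost surely $C^3$, and it is as smooth as we like if $\nu$ is large.

\begin{theorem}\label{ThRandom}
Let $d\ge2$ and let $f$ be any admissible map. Put $f_t=(\id+tX)\circ f$, and let $T\ni0$ be the open set of $t\in\R$ such that $|t|\sup\|DX\|<1$ and $f_t$ is admissible. For almost every $X$, the map $f_t$ has linear response for almost every $t\in T$, and $R_\phi\in W^{1,p}_{\rm loc}(T)$ for all Lipschitz $\phi$ and all $p<\infty$. In particular, $R_\phi$ is recovered by integrating the linear response formula.
\end{theorem}

\begin{remark}
Take $d\ge2$ mixing $C^3$ PEUMs which map $[0,1]$ into $(0,1)$ and have nonperiodic critical points. Their product $f$ is admissible (see Section \ref{Maps}), and $f_t$ is a coupled map lattice with interaction $X$. So, although a single typical PEUM has no linear response, two or more of them have it for almost every interaction and almost every small coupling strength. Applied to one factor of an uncoupled product, \cite{dLS} also shows that admissible maps without linear response exist in every dimension.
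\end{remark}

Our method says nothing about an individually prescribed map, and we do not determine the best exponent $\alpha$.

The plan of the paper is the following.

Section \ref{Prelim} contains the definitions and the facts about transfer operators that we need.

In Section \ref{Equi} we prove that the singular hypersurfaces equidistribute for almost every parameter. Mixing applies to a layer around the hypersurface only if the layer is not too thin. We compare a thin layer with a thick one by a second moment estimate. The main step is an integration by parts in the parameter, in a direction which moves one point across the layer and leaves a second point at its level. This is a nonlinear form of the smoothing property of the Radon transform, which is absent when $d=1$. It is in the spirit of the transversality method \cite{PS}, and it takes the place of the parameter arguments used on the interval \cite{Sc}.

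In Section \ref{Diff} we show that this equidistribution implies linear response, and we prove Theorem \ref{ThMain}. Theorems \ref{ThEx} and \ref{ThRandom} are proved in Section \ref{Examples}.

\section{Preliminaries}\label{Prelim}

\subsection{Piecewise expanding maps}\label{Maps}

From now on $d\ge2$. A \emph{piecewise expanding map} $f$ of a compact set $\Omega\subset\R^d$ is given by finitely many \emph{cells} $\Omega_i$ and \emph{branches} $f_i$ with the following properties.
\begin{itemize}
\item[(P1)] Each $f_i$ is a $C^3$ diffeomorphism of $\R^d$ whose inverse $h_i$ satisfies $\sup\|Dh_i\|<1$.
\item[(P2)] The cells have disjoint interiors, their union is $\Omega$, and $f_i(\Omega_i)\subset\operatorname{int}\Omega$.
\item[(P3)] $\Omega_i=\{x: p_e(x)\ge0\text{ for all }e\in E_i\}$, where the $E_i$ are disjoint finite sets of \emph{faces}. Each $p_e$ is a $C^3$ function with regular value $0$. Two functions belonging to the same cell have independent gradients at their common zeros in that cell.
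\end{itemize}
We put $f=f_i$ on $\Omega_i$, using the first available branch on the null set where cells overlap.

For a word $w=w_0\dots w_{n-1}$ let $f_w=f_{w_{n-1}}\circ\dots\circ f_{w_0}$, $h_w=f_w^{-1}$ and $\Jac_w=|\det Dh_w|$. Let $\Omega_w$ be the compact set of $x$ such that $f_{w_0\dots w_{l-1}}(x)\in\Omega_{w_l}$ for $0\le l<n$. The transfer operator on $L^1(\Omega)$ is
$$\cL u=\sum_i\cM_i(u1_{\Omega_i}),\qquad\text{where }\cM_wu=\Jac_w\cdot\, u\circ h_w .$$

\begin{definition}
The map $f$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] for some $N$ we have $\displaystyle\sup_x\sum_{|w|=N,\ \Omega_w\ni x}\|(Df_w(x))^{-1}\|<1$;
\item[(A2)] there is a density $\rho$ with $\cL^nu\to\rho\int u$ in $L^1$ for all $u\in L^1(\Omega)$.
\end{itemize}
\end{definition}

Condition (A1) is a multiplicity condition of the type used in \cite{Cw}. Without some such assumption there may be no a.c.i.m. \cite{Bu}. Given (A1), condition (A2) says that the a.c.i.m. $\mu=\rho\,dx$ is unique and mixing. For the product of PEUMs in the introduction, a point lies in at most $2^d$ sets $\Omega_w$ of any given length, which gives (A1). Condition (A2) holds because it holds for product functions, which span a dense subspace.

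A \emph{family} consists of maps with the same $\Omega$ and the same index sets, such that $f_i$ and $p_e$ are jointly $C^3$ in the point and the parameter. The parameter ranges over an open subset of some $\R^m$.

All our arguments are local near an admissible map. Fix a closed ball $B$ which contains the $2$-neighborhood of $\Omega$ and is mapped into its interior by every $h_i$. The distance between two maps is the $C^3(B)$ distance between their data $f_i,h_i,p_e$. We denote by $\cU$ a small neighborhood of the given map. In $\cU$ we have $h_i(B)\subset B$ and $\|Dh_i\|\le\lambda^{-1}<1$ on $B$. Define the enlarged cells
$$\Omega_i^r=\{x:\ \dist(x,\Omega)\le1,\ p_e(x)\ge-r\text{ for all }e\in E_i\}.$$
By compactness there is $r_0>0$ with two properties, valid throughout $\cU$ for $r\le r_0$. The condition $\dist(x,\Omega)\le 1$ can be replaced by $x\in B$, and $f_i(\Omega_i^r)$ lies in a fixed compact subset of $\operatorname{int}\Omega$.

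The letters $C,c$ denote positive constants which depend only on $\cU$, on the $C^3$ bounds of the family, and on the exponents and transversality constants in the hypotheses. The norm $\|\cdot\|_{\Lip}$ includes the supremum norm. We write $H=1_{[0,\infty)}$ and $H_r(s)=H_1(s/r)$, where $H_1$ is smooth and nondecreasing, vanishes for $s\le1/2$, and equals $1$ for $s\ge1$.

\subsection{Auxiliary facts and transfer operators}

Since $0$ is a regular value of $p_e$, every ball $O$ of radius $r$ satisfies
\begin{equation}\label{Vol}
\begin{split}
\Leb\{x\in O\cap B:|p_e|\le\delta\}&\le C\delta r^{d-1},\\
\Area\{x\in O\cap B:p_e=0\}&\le Cr^{d-1}.
\end{split}
\end{equation}

For $z\in B$ and a word $w$ of length $n$, the \emph{backward orbit} is $z_n=z$, $z_l=h_{w_l}(z_{l+1})$. In a family, consider it as a function of $z$ and of the parameter. Then
\begin{equation}\label{Back}
\|z_l\|_{C^3}\le C,\qquad |\nabla\log\Jac_w|\le Cn .
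\end{equation}
Indeed, by induction on the order, a derivative of $z_l$ is at most $C$ plus $\lambda^{-1}$ times the same derivative of $z_{l+1}$.

Let $\var u$ be the total variation of the gradient of $u$ on $\R^d$, and let $\|u\|_{BV}=\|u\|_1+\var u$. Functions on $\Omega$ are extended by zero.

\begin{lemma}\label{Cut}
Let $q$ be $C^2$ on a closed ball $O$, with $\|q\|_{C^2}\le M$ and $|q|+|\nabla q|\ge1/M$. If $u\in BV$ is supported in the interior of $O$, then
$$\var(uH(q))\le\var u+M'\|u\|_1,\qquad\int_{|q|\le r}|u|\le M'r\|u\|_{BV},$$
where $M'$ is bounded by a polynomial in $M$.
\end{lemma}

\begin{proof}
By approximation we may take $u$ smooth. The field $Y=\nabla q/\sqrt{q^2+|\nabla q|^2}$ has length at most one and is the unit normal on $\{q=0\}$. Hence
$$\int_{q=0}|u|\,d\Area=\int_{q<0}\operatorname{div}(|u|Y)\le\int_{q<0}|\nabla u|+M'\|u\|_1 .$$
Adding $\int_{q>0}|\nabla u|$ gives the first claim. For the second, apply this inequality to $q-s$ with $|s|\le1/(2M)$ and use the coarea formula. The claim is trivial for $r>1/(2M)$.
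\end{proof}

We shall also use the operator with overlapping cells,
$$\cL_{[r]}u=\sum_i\cM_i(u1_{\Omega_i^r}).$$
Parts (a) and (b) below are standard, and the proof follows \cite{Cw,KL}.

\begin{proposition}\label{Gap}
If $\cU$ and $r_0$ are small, all maps in $\cU$ are admissible. Moreover there is $\theta<1$ such that for $f,\tilde f\in\cU$, $r\le r_0$ and $u\in BV$ supported in $\Omega$,
\begin{itemize}
\item[(a)] $\|\rho\|_{BV}\le C$ and $\|\cL^nu-\rho\int u\|_{BV}\le C\theta^n\|u\|_{BV}$;
\item[(b)] $\|(\cL-\tilde\cL)u\|_1\le C\dist(f,\tilde f)\|u\|_{BV}$;
\item[(c)] $\|\cL_{[r]}^nu\|_{BV}\le Ce^{Crn}\|u\|_{BV}$.
\end{itemize}
\end{proposition}

\begin{proof}
By (A1) we can cover $\Omega$ by the interiors of finitely many small closed balls $O$ with
$$\sum_{|w|=N,\ \Omega_w\cap O\ne\emptyset}\ \sup_O\|(Df_w)^{-1}\|<\alpha_0<1 .$$
By compactness this persists in $\cU$, also when the cells are replaced by $\Omega_i^r$. A subordinate smooth partition of unity satisfies $\sum_O\var(\chi_Ou)\le\var u+C\|u\|_1$. The function $\cL_{[r]}^Nu$ is a sum over $O$ and $w$ of terms $\cM_wv$, where $v$ is the product of $\chi_Ou$ and boundedly many factors $H(q)$. Since
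$\var\cM_wv\le\sup_O\|(Df_w)^{-1}\|\var v+C\|v\|_1$,
Lemma \ref{Cut} gives
\begin{equation}\label{LYineq}
\var\cL_{[r]}^Nu\le\alpha_0\var u+C_0\|u\|_1\qquad(0\le r\le r_0).
\end{equation}
The same lemma shows that $\cL_{[r]}$ is bounded on $BV$ and that $\|\cL_{[r]}u\|_1\le\|u\|_1+Cr\|u\|_{BV}$. Thus $\cL_{[r]}^N$ has norm at most $1+Cr$ for the norm $\max(\|u\|_1,(1-\alpha_0)C_0^{-1}\var u)$. This proves (c).

For (b), the cells of the two maps differ only inside the sets $\{|p_e|\le\dist(f,\tilde f)\}$, to which Lemma \ref{Cut} applies. The maps $(1-y)h_i+y\tilde h_i$, $0\le y\le 1$, are injective on $B$ with Jacobians bounded below. Differentiating in $y$ gives $\|v\circ h_i-v\circ\tilde h_i\|_{L^1(B)}\le C\dist(f,\tilde f)\var v$. The Jacobians differ by $O(\dist(f,\tilde f))$, and (b) follows.

For (a), let $\int u=0$ and $\|u\|_{BV}\le1$. These functions form a compact subset of $L^1$. So, given $\eps>0$, condition (A2) provides $n_1$ with $\|\cL^{n_1}u\|_1\le\eps$ for the central map of $\cU$ and all such $u$. By (b) the bound $2\eps$ holds throughout $\cU$, after shrinking it. Iterating \eqref{LYineq} with $r=0$ gives $\|\cL^{n_1+n_2}u\|_{BV}\le C\alpha_0^{n_2/N}+C\eps$, which is at most $1/2$ for suitable $\eps$ and $n_2$. This implies (a), and hence (A2).
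\end{proof}

\subsection{Transversality}

For $e\in E_i$ and $\delta\le r_0$, define the \emph{layer} around the face $e$ and its measure by
$$S_e^\delta=\{x\in\Omega_i^\delta:p_e(x)\le\delta\},\qquad\sigma_{e,\delta}=\delta^{-1}\Leb|_{S_e^\delta}.$$
By \eqref{Vol} these measures have bounded mass, and
\begin{equation}\label{Frost}
\sigma_{e,\delta}(O)\le Cr^{d-1}\quad\text{for every ball $O$ of radius $r$}.
\end{equation}
The \emph{orbit} of $x\in S_e^\delta$ always starts with the branch $i$. That is, $x_0=x$, $x_1=f_i(x)$, and $x_{n+1}=f(x_n)$ for $n\ge1$. Its \emph{itinerary} $w_0=i,w_1,\dots$ is the sequence of branches used.

Let $f_\omega$, $\omega\in\R^m$, be a family of admissible maps in which the functions $p_e$ do not depend on $\omega$. Put
$$\xi_k=Dp_e(x)\,(Df_{w_0\dots w_{k-1}}(x))^{-1},\qquad
\cJ_n(\omega,x)=\sum_{k=1}^n\xi_k\,\partial_\omega f_{w_{k-1}}(x_{k-1}).$$
This is a linear form on $\R^m$, which we identify with a vector. Since $|\xi_k|\le C\lambda^{-k}$, it converges to a limit $\cJ(\omega,x)$ with error $O(\lambda^{-n})$. On the interval, $\cJ$ is proportional to the transversality sum of \cite{Ts,BS}.

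Let $P_w(\omega,z)=p_e(h_w(z))$. If $w$ consists of the first $n$ symbols of the itinerary of $x$, then differentiating $f_w\circ h_w=\id$ in $\omega$ gives
\begin{equation}\label{GradP}
(\nabla_\omega P_w)(\omega,x_n)=-\cJ_n(\omega,x).
\end{equation}

\begin{definition}
The family is \emph{transversal} if every parameter is the center of a closed cube $W$ for which there are $C,\gamma>0$ such that, for all faces $e$, all $n\ge1$, all small $\tau$ and all $\delta,\delta'\le\tau$,
\begin{gather}
\int_W\sigma_{e,\delta}\{x:|\cJ_n(\omega,x)|\le\tau\}\,d\omega\le C\tau^\gamma,\tag{T1}\\
\int_W(\sigma_{e,\delta}\times\sigma_{e,\delta'})\{(x,y):|\cJ(\omega,x)\wedge\cJ(\omega,y)|\le\tau\}\,d\omega\le C\tau^\gamma.\tag{T2}
\end{gather}
\end{definition}

\section{Equidistribution of the faces}\label{Equi}

\subsection{Regular maps}

We first state the property of a single map which will imply linear response. Let $\Sigma_r$ be the set of $z\in\Omega$ such that $|p_{e'}(z)|\le r$ for some face $e'$. For $e\in E_i$, let $\cB_e(n,r)$ be the set of $x\in S_e^{r_0}$ such that
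$$p_{e'}(x)\le r\text{ for some }e'\in E_i\setminus\{e\},\quad\text{or}\quad x_k\in\Sigma_r\text{ for some }1\le k\le n.$$
Let $\cE_e(n,\delta)$ be the supremum of the modulus of
\begin{equation}\label{Disc}
\int\Big[\Phi\Big(x,\frac{p_e(x)}\delta,x_n\Big)-\int\Phi\Big(x,\frac{p_e(x)}\delta,y\Big)d\mu(y)\Big]d\sigma_{e,\delta}(x)
\end{equation}
over all functions $\Phi(x,u,y)$ on $\R^d\times\R\times\R^d$ which vanish for $|u|\ge1/2$ and satisfy $\|\Phi\|_{\Lip}\le1$. A number is \emph{dyadic} if it is a negative integer power of $2$.

\begin{definition}
For small $a>0$, let $K_a(f)\in[1,\infty]$ be the least $K\ge1$ such that, for all faces $e$, all $n\ge1$ and all dyadic $\delta\le a$,
\begin{gather}
\sigma_{e,\delta}(\cB_e(n,\delta))\le Kn^4\delta^a,\tag{R1}\\
\cE_e(n,\delta)\le K|\log\delta|^2e^{-an}.\tag{R2}
\end{gather}
The map $f$ is \emph{regular} if $K_a(f)<\infty$ for some $a>0$.
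\end{definition}

Decreasing $a$ does not increase $K_a$. In the rest of this section $f_\omega$ is a transversal family. The cube $W$ is as in (T1) and (T2), and so small that its maps lie in $\cU$. We write $W'$ for the concentric cube of half the size.

\begin{theorem}\label{ThReg}
There is $a>0$ such that $\int_{W'}K_a(f_\omega)\,d\omega<\infty$.
\end{theorem}

\subsection{Returns to the singular set}

\begin{lemma}\label{Returns}
For $n\ge1$ and $\delta\le r\le r_0$ we have
$$\int_W\sigma_{e,\delta}(\cB_e(n,r))\,d\omega\le Cn^2r^c .$$
\end{lemma}

\begin{proof}
We may assume that $r$ is small. By the independence of gradients in (P3), the condition $p_{e'}(x)\le r$ contributes $O(r)$.

Fix $1\le k\le n$ and put $\tau=r^{1/3}$. By (T1), the pairs $(\omega,x)$ with $|\cJ_k|\le\tau$ contribute $O(\tau^\gamma)$. Divide $W$ into equal cubes $Q$ whose side $\ell$ is comparable to a small multiple of $\tau/k$. For $z\in\Sigma_r$, let $\mathcal W(Q,z)$ be the set of words $w=iw'$ of length $k$ with the following property: for some $\omega\in Q$ the point $h_w(z)$ lies in $S_e^\delta$, its itinerary begins with $w$, and $|\nabla_\omega P_w(\omega,z)|>\tau$. Take $z=x_k$ as the variable of integration and use \eqref{GradP}. The remaining pairs with $x_k\in\Sigma_r$ then have measure at most
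\begin{equation}\label{RetSum}
\sum_Q\int_{\Sigma_r}\sum_{w\in\mathcal W(Q,z)}\ \sup_{Q}\Jac_w(z)\ \frac{\Leb\{\omega\in Q:|P_w(\omega,z)|\le\delta\}}{\delta}\,dz .
\end{equation}

Let $w\in\mathcal W(Q,z)$. The second derivatives of $P_w$ are bounded by \eqref{Back}, so one partial derivative in $\omega$ has modulus at least $c\tau$ on all of $Q$. The fraction in \eqref{RetSum} is therefore at most $C\ell^{m-1}/\tau$.

Now move the parameter to the center of $Q$. By \eqref{Back} the backward orbit of $z$ moves by $O(\ell)$, and $\Jac_w$ changes by a bounded factor. At the center we thus have $z_1\in\Omega$ and $z_l\in\Omega_{w_l}^{C\ell}$ for $1\le l<k$. Consequently
$$\sum_{w\in\mathcal W(Q,z)}\sup_Q\Jac_w(z)\le C\,\cL_{[C\ell]}^{k-1}1_\Omega(z),$$
where the operator is taken at the center of $Q$. Since $k\ell\le C$, the right side has bounded $BV$ norm by Proposition \ref{Gap}(c). Its integral over $\Sigma_r$ is $O(r)$ by Lemma \ref{Cut}. There are $O(\ell^{-m})$ cubes, so \eqref{RetSum} is at most $Cr/(\ell\tau)\le Ckr^{1/3}$. Summing over $k$ completes the proof.
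\end{proof}

\subsection{The second moment}

\begin{proposition}\label{Moment}
Let $\psi$ on $\R^d$ and $\eta$ on $\R$ be complex functions of $C^1$ norm at most one, with $\eta$ supported in $(-1,1)$. Let $\phi$ be measurable with $|\phi|\le1$. Put
$$Z_\delta(\omega)=\int\psi(x)\,\eta\Big(\frac{p_e(x)}{\delta}\Big)\Big[\phi(x_n)-\int\phi\,d\mu_\omega\Big]d\sigma_{e,\delta}(x).$$
Then $\int_{W'}|Z_\delta|^2d\omega\le Ce^{-cn}$ for all $n\ge1$ and $\delta\le r_0$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Put
$$\bar\delta=\theta^{n/2},\qquad r=\bar\delta^{1/10},\qquad\eta_\delta(s)=\delta^{-1}\eta(s/\delta).$$

\emph{Thick layers.} By \eqref{Vol} and Lemma \ref{Cut}, the function $u=\psi\,\eta_\delta(p_e)1_{\Omega_i^\delta}$ has $BV$ norm $O(1/\delta)$. Proposition \ref{Gap}(a), applied to $\cM_iu$, gives $|Z_\delta|\le C\theta^n/\delta$. This settles the case $\delta\ge\bar\delta$. It remains to estimate $Z_\delta-Z_{\bar\delta}$ for $\delta<\bar\delta$.

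\emph{A cutoff.} The functions $\eta_\delta$ and $\eta_{\bar\delta}$ have the same integral. Hence $\eta_\delta-\eta_{\bar\delta}=\Theta'$, where $\Theta$ is $C^2$, bounded by $C$, and supported in $[-\bar\delta,\bar\delta]$. Below, $\prod'$ denotes the product over $0\le l<n$ and $e'\in E_{w_l}$ with $(l,e')\ne(0,e)$. Define
$$Y_\phi(\omega)=\int_{S_e^{\bar\delta}}\psi(x)\,\Theta'(p_e(x))\,\phi(x_n)\,{\prod}'H_r(p_{e'}(x_l))\,dx .$$
The product equals $1$ outside $\cB_e(n,r)$. Therefore
$$\Big|Z_\delta-Z_{\bar\delta}-Y_\phi+Y_1\int\phi\,d\mu_\omega\Big|\le C(\sigma_{e,\delta}+\sigma_{e,\bar\delta})(\cB_e(n,r)).$$
The right side is bounded, and its integral is $O(n^2r^c)$ by Lemma \ref{Returns}. So it suffices to estimate $Y_\phi$ in $L^2(W')$.

\emph{Backward coordinates.} Taking $z=x_n$ as the variable, we get
$$Y_\phi(\omega)=\sum_{|w|=n,\ w_0=i}\ \int_\Omega\phi(z)\,A_w(\omega,z)\,\Theta'(P_w(\omega,z))\,dz,$$
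where $A_w=\psi(z_0)\Jac_w\prod'H_r(p_{e'}(z_l))$. In this formula the factor $\phi(z)$ does not depend on $\omega$, and the other factors are $C^1$ in $\omega$. Let $A_w^*=\Jac_w\prod'1_{\{p_{e'}(z_l)>0\}}$. By \eqref{Back},
\begin{equation}\label{Abound}
|A_w|\le A_w^*,\qquad|\nabla_\omega A_w|\le Cnr^{-1}A_w^* .
\end{equation}
Reversing the change of variables, we find for every $\omega$ and every $\Psi\ge0$ that
\begin{gather}
\sum_w\int A_w^*\,|\Theta'(P_w)|\,\Psi(z_0)\,dz\le\int\Psi\,d(\sigma_{e,\delta}+\sigma_{e,\bar\delta}),\label{Mass1}\\
\sum_w\int A_w^*\,|\Theta(P_w)|\,dz\le C\Leb(S_e^{\bar\delta})\le C\bar\delta.\label{Mass2}
\end{gather}

\emph{Integration by parts.} Let $\zeta\ge0$ be smooth, equal to $1$ on $W'$, and supported inside $W$. Then $\int\zeta|Y_\phi|^2d\omega$ is at most
\begin{equation}\label{Double}
\sum_{w,\tilde w}\iint\Big|\int\zeta\,A\,\Theta'(P)\,\overline{\tilde A\,\Theta'(\tilde P)}\,d\omega\Big|\,dz\,d\tilde z,
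\end{equation}
where $A,P$ refer to $(w,z)$ and $\tilde A,\tilde P$ refer to $(\tilde w,\tilde z)$. Gradients are now taken in $\omega$. Let $\Gamma=|\nabla P\wedge\nabla\tilde P|^2$. We split the inner integral by means of the factors $1-H_{r^2}(\Gamma)$ and $H_{r^2}(\Gamma)$.

On the support of the first part, \eqref{GradP} gives $|\cJ(\omega,z_0)\wedge\cJ(\omega,\tilde z_0)|\le r+C\lambda^{-n}$. By \eqref{Mass1} and (T2), this part contributes at most $C(r+\lambda^{-n})^\gamma$ to \eqref{Double}.

For the second part we use the vector field
$$V=\frac{|\nabla\tilde P|^2\,\nabla P-\langle\nabla P,\nabla\tilde P\rangle\,\nabla\tilde P}{\Gamma}.$$
It satisfies $V\cdot\nabla P=1$ and $V\cdot\nabla\tilde P=0$, so that
$$\Theta'(P)\,\overline{\Theta'(\tilde P)}=V\cdot\nabla\Big[\Theta(P)\,\overline{\Theta'(\tilde P)}\Big].$$
By \eqref{Back}, the field $H_{r^2}(\Gamma)V$ has $C^1$ norm $O(r^{-4})$. We integrate by parts and use \eqref{Abound}. The second part of the inner integral is then at most
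$$Cnr^{-5}\int_WA^*\,|\Theta(P)|\ \tilde A^*\,|\Theta'(\tilde P)|\,d\omega .$$
By \eqref{Mass1} and \eqref{Mass2}, its contribution to \eqref{Double} is at most $Cnr^{-5}\bar\delta=Cn\bar\delta^{1/2}$. All the errors are exponentially small in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThReg}]
Fix a smooth function $\eta_0$ which is supported in $(-1,1)$ and equals $1$ on $[-1/2,1/2]$. Replacing $\Phi$ by $\eta_0(u)\Phi$ in \eqref{Disc} defines a signed measure $\mathfrak m_\omega$ on $\R^{2d+1}$. It has bounded mass and is supported in a fixed compact set. Proposition \ref{Moment}, applied to exponentials, gives
$$\int_{W'}|\widehat{\mathfrak m}_\omega(\xi)|^2d\omega\le C(1+|\xi|)^4e^{-cn}.$$
Hence the norm of $\mathfrak m_\omega$ in the Sobolev space $W^{-d-3,2}$ has integral $O(e^{-cn/2})$ over $W'$. Mollifying $\Phi$ at a scale $s$ shows that
$$\cE_e(n,\delta)\le Cs+Cs^{-d-3}\|\mathfrak m_\omega\|_{W^{-d-3,2}}.$$
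Take $s=e^{-cn/(2d+8)}$. Together with Lemma \ref{Returns}, this yields $a>0$ such that
$$\int_{W'}\cE_e(n,\delta)\,d\omega\le Ce^{-2an},\qquad\int_{W'}\sigma_{e,\delta}(\cB_e(n,\delta))\,d\omega\le Cn^2\delta^{2a}.$$
Finally,
$$K_a\le1+\sum_{e,n,\delta}\Big(\frac{\sigma_{e,\delta}(\cB_e(n,\delta))}{n^4\delta^a}+\frac{e^{an}\cE_e(n,\delta)}{|\log\delta|^2}\Big),$$
where $\delta\le a$ is dyadic, and the right side is integrable.
\end{proof}

\begin{remark}\label{RmRandom}
Conditions (T1) and (T2) were used only to discard sets, and the measures of these sets enter Lemma \ref{Returns} and Proposition \ref{Moment} linearly. Suppose that the family depends on an additional random parameter, and that it stays in $\cU$ with uniform $C^3$ bounds. If (T1) and (T2) hold in expectation, then the same proof shows that $\int_{W'}K_a\,d\omega$ has finite expectation.
\end{remark}

\section{Differentiability set for the response}\label{Diff}

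\begin{theorem}\label{ThLR}
A regular map $f\in\cU$ has linear response. The constant in Definition \ref{DefLR} can be taken to be $CK_a(f)$. Here $C$, $\alpha$ and the range of $t$ depend only on $\cU$, on $a$, and on the domain and the $C^3$ bounds of the family.
\end{theorem}

During the proof we write $K=K_a(f)$. Decreasing $a$, we assume that $a\le\min(r_0,1/4)$ and $\theta\le e^{-a}$. We fix a family $f_t$ with $f_0=f$, whose cells may move. We also fix a Lipschitz function $\phi$ on $\R^d$, normalized so that $\|\phi\|_{\Lip}\le1$ and $\int\phi\,d\mu=0$.

\subsection{Saltus part}

We first compute the change of a finite iterate. It consists of a piecewise smooth part and of thin layers along the jumps. Losses which are exponential in the number of perturbed steps will be harmless.

Fix a smooth probability density $u_0$ supported in $\Omega$. Let $s=(t,t')$. Choose a pattern $t_0,\dots,t_{k-1}$ in which each entry is one of the symbols $0,t,t'$, and put
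$$v_s=\cL_{t_{k-1}}\cdots\cL_{t_0}u_0 .$$
For a word $w$ of length $k$, form the backward orbit $z_l$ and the Jacobian $\Jac_w$ using the parameter $t_l$ at step $l$. The proof of \eqref{Back} applies to them. Let $\zeta$ be smooth, equal to $1$ on $\Omega$, and supported inside $B$. For indices $j=(l,e)$ with $0\le l<k$ and $e\in E_{w_l}$, put
$$q_j^s(z)=p_{e,t_l}(z_l),\qquad U_w^s(z)=\zeta(z)u_0(z_0)\Jac_w(z).$$
We suppress the dependence of $q_j^s$ on $w$. Then
$$v_s=\sum_wU_w^s\prod_jH(q_j^s).$$
As functions of $(s,z)$ with $z\in B$, the $q_j^s$ have bounded $C^3$ norms, and the $U_w^s$ have $C^2$ norms at most $C^k$. Also $|q_j^s|+|\nabla_zq_j^s|\ge C^{-k}$. The map $z\mapsto z_l$ is a contraction which shrinks tangent vectors by at most $C^k$. So \eqref{Vol} gives, for every ball $O$ of radius $r$,
\begin{equation}\label{Volk}
\begin{split}
\Leb\{z\in O\cap B:|q_j^s|\le\delta\}&\le C^k\delta r^{d-1},\\
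\Area\{z\in O\cap B:q_j^s=0\}&\le C^kr^{d-1}.
\end{split}
\end{equation}

Let $N_w(r)$ be the set of $z\in B$ such that $q_j^0(z)\ge-r$ for all $j$, and $q_j^0(z)\le r$ for at least two indices $j$.

\begin{lemma}\label{Edges}
For $r\le a/4$ the set $N_w(r)$ can be covered by $C^kKr^{1+a-d}$ balls of radius $r$.
\end{lemma}

\begin{proof}
Order the indices so that $l$ is nondecreasing. For a point of $N_w(r)$, let $(l,e)$ and $(l',e')$ be the first two indices with $q^0\le r$. Let $z$ be within $cr$ of this point, with $c$ small. At $z$ all the $q_j^0$ are at least $-2r$, the two chosen ones are at most $2r$, and those between them are positive.

Take a dyadic $\delta\in[2r,4r]$. Then $z_l\in S_e^\delta$, and outside a null set its orbit begins with $z_l,\dots,z_{l'}$. So $z_l\in S_e^\delta\cap\cB_e(k,\delta)$, whether $l'=l$ or $l'>l$. By (R1) this set has volume at most $Kk^4\delta^{1+a}$. Summing over $(l,e)$, we see that the $cr$-neighborhood of $N_w(r)$ has volume at most $C^kKr^{1+a}$. A maximal $cr$-separated subset of $N_w(r)$ provides the centers of the balls.
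\end{proof}

Let $\eps=|s|$ be small. Choose a dyadic $\delta$ comparable to $\eps$ such that $|q_j^s-q_j^0|\le\delta/4$ on $B$. For $\delta\le r\le a/4$ put
$$\Delta_j=H(q_j^s)-H(q_j^0),\qquad\chi_j=\prod_{j'\ne j}H_r(q_{j'}^0).$$

\begin{lemma}\label{Expand}
With an error of $L^1$ norm at most $C^kK\eps r^a$,
\begin{equation}\label{Exp}
v_s-v_0=\sum_w\big(D_sU_w^s|_{s=0}\,s\big)\prod_jH(q_j^0)+\sum_{w,j}U_w^0\,\chi_j\,\Delta_j .
\end{equation}
\end{lemma}

\begin{proof}
Consider the identity
$$\prod_jH(q_j^s)-\prod_jH(q_j^0)=\sum_j\chi_j\Delta_j .$$
Both sides vanish if all $|q_j^0|>\delta$, and also if some $q_j^0<-r$. If $|q_j^0|\le\delta$ and all the other $q_{j'}^0$ exceed $r$, then both sides equal $\Delta_j$. So the identity can fail only on $N_w(r)\cap\bigcup_j\{|q_j^0|\le\delta\}$. By Lemma \ref{Edges} and \eqref{Volk}, this set has volume at most $C^kK\delta r^a$. Both sides are $O(k)$ there. The remaining errors come from expanding $U_w^s$, and they are $O(C^k\eps^2)$ by Taylor's formula and \eqref{Volk}.
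\end{proof}

\subsection{Short and long times}

\begin{lemma}\label{Short}
For every pattern there is a linear form $\ell$ such that
$$\Big|\int\phi\,(v_s-v_0)-\ell(s)\Big|\le C^kK\eps^{1+a/2}.$$
\end{lemma}

\begin{proof}
Use Lemma \ref{Expand} with $r=\eps^{1/2}$. The first sum in \eqref{Exp} is linear in $s$. For a term of the second sum, put $\Psi=\phi\,U_w^0\chi_j$, so that $\|\Psi\|_{\Lip}\le C^k/r$. Put $q=q_j^{ys}$ with $0\le y\le1$. Then $\int\Psi\Delta_j$ is the integral over $y$ of
\begin{align*}
\frac d{dy}\int\Psi H(q)&=\int_{q=0}\Psi\,\frac{\partial_yq}{|\nabla q|}\,d\Area\\
&=-\int H(q)\operatorname{div}\Big(\Psi\,\partial_yq\,\frac{\nabla q}{q^2+|\nabla q|^2}\Big).
\end{align*}
The divergence is $O(C^k\eps/r)$, and its derivative in $y$ is $O(C^k\eps^2/r)$. By \eqref{Volk}, $H(q)$ changes on a set of volume $O(C^k\eps)$. So the displayed quantity differs from its value at $y=0$ by $O(C^k\eps^2/r)$.

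In the surface integral at $y=0$, replace $\chi_j$ by $\prod_{j'\ne j}H(q_{j'}^0)$. This affects only $N_w(r)\cap\{q_j^0=0\}$, which has area at most $C^kKr^a$ by Lemma \ref{Edges} and \eqref{Volk}. The error is therefore $O(C^kK\eps r^a)$. The resulting integral is linear in $s$ and does not involve $r$.
\end{proof}

\begin{lemma}\label{Long}
For every pattern and every $n\ge0$,
$$\Big|\int\phi\circ f^n\,(v_s-v_0)\Big|\le C^kK\eps\big(|\log\eps|^2e^{-a^2n/2}+\eps^a\big).$$
\end{lemma}

\begin{proof}
Use Lemma \ref{Expand} with $r=\max(\delta,\frac a4e^{-an/2})$. Its error has the required size. All terms of \eqref{Exp} are supported in $\Omega$. The first sum has $BV$ norm $O(C^k\eps)$ by Lemma \ref{Cut}, so it contributes $O(C^k\eps\theta^n)$.

Consider the term of the second sum with $j=(l,e)$. We have $\Delta_j=H(u+\beta)-H(u)$, where $u=q_j^0/\delta$ and $\beta=(q_j^s-q_j^0)/\delta$. Note that $|\beta|\le1/4$ and $|\nabla\beta|\le C$. Replace $H$ by $H_r$ in this expression. By \eqref{Volk} the cost in $L^1$ is $O(C^k\delta r)$.

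Now take $x=z_l$, computed at $s=0$, as the variable of integration. Thus $z=z(x)=f_{w_l\dots w_{k-1}}(x)$. At almost every point where the integrand is nonzero, $x\in S_e^\delta$ and $z(x)$ is the point $x_{k-l}$ of its orbit. So the term contributes
$$\delta\int\Phi\big(x,p_e(x)/\delta,x_{n+k-l}\big)\,d\sigma_{e,\delta}(x),$$
where
$$\Phi(x,u,y)=(U_w^0\chi_j)(z(x))\,|\det Dz(x)|\,\big[H_r(u+\beta(z(x)))-H_r(u)\big]\,\phi(y).$$
This function vanishes for $|u|\ge1/2$, has zero $\mu$-average in $y$, and satisfies $\|\Phi\|_{\Lip}\le C^k/r$. By (R2) the contribution is at most
$$C^kK\delta|\log\delta|^2r^{-1}e^{-an}\le C^kK\eps|\log\eps|^2e^{-an/2}.\qedhere$$
\end{proof}

\subsection{Differentiability points}

\begin{proof}[Proof of Theorem \ref{ThLR}]
For $t'\in\{0,t\}$ put
$$G_n(t,t')=\int\phi\circ f^n\,(\cL_t-\cL_0)\rho_{t'}\,dx .$$
Then $G_n(t,0)=\int\phi\circ f^n\circ f_t\,d\mu$. The identity $(I-\cL_0)(\rho_t-\rho_0)=(\cL_t-\cL_0)\rho_t$ and Proposition \ref{Gap} give
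\begin{equation}\label{Series}
R_\phi(t)-R_\phi(0)=\sum_{n\ge0}G_n(t,t),\qquad|G_n(t,t')|\le C\min(|t|,\theta^n).
\end{equation}
Let $F_{n,k}(t,t')=\int\phi\circ f^n\,\cL_t\cL_{t'}^ku_0\,dx$. By Proposition \ref{Gap} again,
\begin{equation}\label{Trunc}
G_n(t,t')=F_{n,k}(t,t')-F_{n,k}(0,t')+O(\theta^k|t|).
\end{equation}

Apply Lemma \ref{Short} to $\cL_0^n\cL_t\cL_{t'}^ku_0$. We obtain linear forms $\ell_{n,k}$, which do not depend on the choice of $t'$, such that
$$G_n(t,t')=\ell_{n,k}(t)+O\big(\theta^k|t|+C^{n+k}K|t|^{1+a/2}\big).$$
Letting $t\to0$ shows that $\|\ell_{n,k}-\ell_{n,k'}\|\le C\theta^k$ for $k'>k$. Denote the limit of $\ell_{n,k}$ by $\kappa_n$, and put $L=|\log|t||$. For a constant $M\ge e$ and all $k\ge1$ we then have
\begin{align}
|G_n(t,t')-\kappa_n(t)|&\le M|t|\big(\theta^k+M^{n+k}K|t|^{a/2}\big),\label{EstA}\\
|G_n(t,t')|&\le M|t|\big(\theta^k+M^kK(L^2e^{-a^2n/2}+|t|^a)\big).\label{EstB}
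\end{align}
The second bound follows from \eqref{Trunc} and Lemma \ref{Long}. By \eqref{EstA} with $t'=0$, the form $\kappa_n$ is the derivative in Definition \ref{DefLR}. By \eqref{Series}, $\|\kappa_n\|\le C$.

Put $b_1=a/(8\log M)$ and $b_2=a^2b_1/(4\log M)$. Take $k=\lceil b_1L\rceil$ in \eqref{EstA} and $k=\lceil b_2L\rceil$ in \eqref{EstB}. For some $\alpha\in(0,1/2)$ this gives
\begin{align*}
|G_n(t,t)-\kappa_n(t)|&\le CK|t|^{1+2\alpha}&&\text{if }n\le b_1L,\\
|G_n(t,t)|&\le CK|t|^{1+2\alpha}&&\text{if }n\ge b_1L.
\end{align*}
For large $n$ both bounds apply when $|t|=e^{-n/b_1}$. Hence $\|\kappa_n\|\le CKe^{-2\alpha n/b_1}$, and the terms $\kappa_n(t)$ with $n\ge b_1L$ add up to $O(K|t|^{1+2\alpha})$. By \eqref{Series}, the terms $G_n(t,t)$ with $n\ge 2L/|\log\theta|$ add up to $O(|t|^2)$. Only $O(L)$ terms remain, so
$$\Big|R_\phi(t)-R_\phi(0)-\sum_n\kappa_n(t)\Big|\le CKL|t|^{1+2\alpha}\le CK|t|^{1+\alpha}.\qedhere$$
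\end{proof}

\subsection{Absolute continuity and Whitney smoothness}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Countably many cubes $W'$ cover the parameter set. So part (A) follows from Theorems \ref{ThReg} and \ref{ThLR}. More precisely, $K(\omega)=K_a(f_\omega)$ is integrable on $W'$, and there is $t_*>0$ such that
\begin{equation}\label{Taylor}
|R_\phi(\omega+t)-R_\phi(\omega)-DR_\phi(\omega)t|\le CK(\omega)|t|^{1+\alpha}
\end{equation}
whenever $K(\omega)<\infty$ and $|t|\le t_*$.

By \eqref{Series} we also have Keller's bound $|R_\phi(\omega+t)-R_\phi(\omega)|\le C|t|\,|\log|t||$. Comparing the two bounds at $|t|=t_*K^{-1/\alpha}$ gives $\|DR_\phi(\omega)\|\le C\log(2K)$. Using \eqref{Taylor} below this scale and Keller's bound above it, we obtain
\begin{equation}\label{Max}
|R_\phi(\omega+t)-R_\phi(\omega)|\le C|t|\log(2K(\omega))\qquad(|t|\le t_*).
\end{equation}
Since $K$ is integrable, the difference quotients of $R_\phi$ are bounded in $L^p(W')$ for every $p<\infty$. This proves (B).

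For (C), let $F=\{\omega\in W':K(\omega)\le M\}$. Its complement in $W'$ has measure $O(1/M)$. Let $\omega,\omega'\in F$ be close, and compare the expansions \eqref{Taylor} at $\omega$ and $\omega'$ on the ball of radius $|\omega-\omega'|$ about $\omega$. We get
$$\|DR_\phi(\omega)-DR_\phi(\omega')\|\le CM|\omega-\omega'|^\alpha .$$
This bound and \eqref{Taylor} extend to the closure of $F$. They are the hypotheses of Whitney's extension theorem \cite[Chapter VI]{St}, which provides a $C^{1+\alpha}$ function equal to $R_\phi$ on $F$.
\end{proof}

\section{Transversal families}\label{Examples}

\subsection{Moving the partition}

\begin{proof}[Proof of Theorem \ref{ThEx}, parts (A) and (B)]
Let $V$ be an affine vector field. In both families, conjugating all branches by $\id+sV$ defines a curve through any given parameter. Its velocity is a linear function of $V$, with locally bounded norm. Along this curve $\partial_sf_i=Df_i\,V-V\circ f_i$ at $s=0$, so the sum defining $\cJ_n$ telescopes:
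$$\cJ_n(x)[V]=Dp_e(x)V(x)-\xi_nV(x_n),\qquad\cJ(x)[V]=Dp_e(x)V(x).$$
For the constant field $V=\nabla p_e(x)$, the first expression is at least $(1-\lambda^{-1})|\nabla p_e(x)|^2$. Hence $|\cJ_n|\ge c$ on thin layers, and (T1) holds.

Given $x\ne y$, there is an affine field of norm $O(|x-y|^{-1})$ which equals $\nabla p_e(x)$ at $x$ and vanishes at $y$. There is another with the roles of $x$ and $y$ exchanged. Evaluating on this pair gives $|\cJ(x)\wedge\cJ(y)|\ge c|x-y|^2$. Since $d\ge2$, condition (T2) follows from \eqref{Frost}.
\end{proof}

\subsection{Affine maps modulo one}

\begin{proof}[Proof of Theorem \ref{ThEx}, part (C)]
Let $\Omega$ be a cube with integer vertices whose interior contains $A[0,1]^d+b$. The cells are the unit cubes $i+[0,1]^d$, $i\in\Z^d$, contained in $\Omega$. The functions $p_e$ are affine, and $f_i(y)=A(y-i)+b$. The conjugacy is $y=Ax+b$.

If $2^d\|A^{-1}\|<1$, then (A1) holds with $N=1$. Let $\int u=0$, and let $\tilde u$ be the periodization of $u$, restricted to $[0,1]^d$ and extended by zero. The Poincar\'e and trace inequalities on the cube give $\var\tilde u\le C_d\var u$. So $\var\cL u\le C_d\|A^{-1}\|\var u$, and (A2) holds when $\|A^{-1}\|$ is small.

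We keep the matrices which have simple spectrum and whose left and right eigenvectors have no zero coordinate. The last condition means that each coordinate vector is cyclic for $A$ and for its transpose. The removed set is thus algebraic. It does not contain the cyclic permutation matrix, so it is closed and null. We work in a small cube $W$ around a remaining admissible parameter.

Let $y$ be a point of a layer, with orbit $y_l$ and itinerary $w_l$, and put $u_l=y_l-w_l$. Then
$$\cJ_n(y)[\dot A,\dot b]=Dp_e\sum_{l<n}A^{-l-1}(\dot Au_l+\dot b).$$
The $\dot b$ component is $Dp_e(I-A^{-n})(A-I)^{-1}$. Its norm is bounded below, which gives (T1). It is also independent of $y$, so
$$|\cJ(y)\wedge\cJ(y')|\ge c\,|\cJ(y)-\cJ(y')| .$$
Let $\Lambda$ be an eigenvalue of $A$ of maximal modulus, with unit right and left eigenvectors $v$ and $v^*$. Evaluate on the real and imaginary parts of $\dot A=v\otimes v^*$. Since $Dp_e\,v\ne0$, we get
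$$|\cJ(y)-\cJ(y')|\ge c\,|\mathcal T(y)-\mathcal T(y')|,\qquad\text{where }\mathcal T(y)=\sum_{l\ge0}\Lambda^{-l}v^*(u_l).$$

The layer is a box. Since $d\ge2$, it is filled by segments parallel to a coordinate vector $\mathbf e$ tangent to the face. Fix one such segment and a complex number $\mathcal T_0$, and let $F$ be the part of the segment where $|\mathcal T-\mathcal T_0|\le|\Lambda|^{-n}$. By Fubini's theorem, (T2) will follow if the length of $F$ is exponentially small in $n$, uniformly in all the choices.

Suppose that $y$ and $y'=y+s\mathbf e$ lie in $F$ and share their first $l\le n$ symbols. Then
$$\mathcal T(y')-\mathcal T(y)=l\,s\,v^*(\mathbf e)+O(|\Lambda|^{-l}).$$
Since $v^*(\mathbf e)\ne0$ and $\|A^l\|\le C|\Lambda|^l$, it follows that
\begin{equation}\label{Takagi}
|s|\le C|\Lambda|^{-l}/l,\qquad|y_l-y_l'|=|sA^l\mathbf e|\le C/l .
\end{equation}
Let $M$ be the largest number of sets $\Omega_w$, $|w|=N$, with a common point, at the center of $W$. There (A1) gives $M<\|A^{-N}\|^{-1}\le|\Lambda|^N$. If $W$ is small, then $M^{1/N}/|\Lambda|\le1-c$ on $W$. By compactness we may also assume that, on $W$, every set of small diameter meets at most $M$ of the sets $\Omega_w$.

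So by \eqref{Takagi}, once $l$ exceeds a constant, each initial word of length $l\le n$ occurring in $F$ has at most $M$ extensions of length $l+N$ occurring in $F$. Hence $F$ is covered by $CM^{n/N}$ intervals of length $C|\Lambda|^{-n}$, as required.
\end{proof}

\subsection{Random deformations}

We embed the one-parameter family in a three-parameter family which is transversal on average. The use of random perturbations follows the idea of prevalence \cite{HSY}.

\begin{proof}[Proof of Theorem \ref{ThRandom}]
Let $\mathbf X=(X_1,X_2,X_3)$ consist of independent copies of \eqref{Field}. For $\omega\in\R^3$ put $Y=\omega\cdot\mathbf X$ and $f_\omega=(\id+Y)\circ f$. The pairs $(\mathbf X,\omega)$ such that $\sup\|DY\|<1$ and $f_\omega$ is admissible form an open set in a separable space. Cover it by the interiors of countably many products $\mathcal X\times W'$, such that $\mathcal X$ is bounded in $C^3$ and the maps corresponding to $\mathcal X\times W$ lie in a single neighborhood $\cU$. We verify (T1) and (T2) in expectation on the event $\mathcal X$.

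Fix $\omega\ne0$. Let $X'$ and $X''$ be the components of $\mathbf X$ along two orthonormal vectors perpendicular to $\omega$. They are independent copies of $X$, and they are independent of $Y$. We condition on a value of $Y$ with $\sup\|DY\|<1$ and $f_\omega\in\cU$. This fixes all orbits. Write $x_k=\hat x_k+Y(\hat x_k)$ with $\hat x_k\in\Omega$. The components of $\cJ_n(\omega,x)$ in the two chosen directions are $\Xi_{x,n}(X')$ and $\Xi_{x,n}(X'')$, where
$$\Xi_{x,n}(V)=\sum_{k=1}^n\xi_kV(\hat x_k),\qquad\Xi_x=\Xi_{x,\infty}.$$
For a functional $\Xi$ of this kind, $\Xi(X)$ is a centered Gaussian variable. By \eqref{Field}, its standard deviation $\|\Xi\|$ is a Hilbert norm equivalent to the dual norm of the periodic Sobolev space $W^{\nu,2}$.

On thin layers we have $|\xi_1|\ge c_0>0$. Choose $k_0$ such that always $\sum_{k>k_0}|\xi_k|\le c_0/4$. For small $s$, call $x$ \emph{separated} if $|x_k-x_1|>s$ for $2\le k\le k_0$. Call a pair $(x,y)$ separated if both points are, and if $|x_k-y_1|>s$ and $|y_k-x_1|>s$ for $1\le k\le k_0$.

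If $|x_k-x_1|\le s$ with $k\ge2$, then $x_k$ is within $Cs$ of the fixed point of the contraction $h_{w_1\dots w_{k-1}}$. This confines $x$ to boundedly many balls of radius $Cs$. For a given $x$, the inequality $|y_k-x_1|\le s$ confines $y$ in the same way. By \eqref{Frost}, the points and the pairs which are not separated have measure $O(s^{d-1})$.

Let $V_x$ be a periodic bump field, supported in the ball of radius $s/2$ about $\hat x_1$ and its translates, such that
$$|V_x|\le1,\qquad\xi_1V_x(\hat x_1)=|\xi_1|,\qquad\|V_x\|_{W^{\nu,2}}\le Cs^{-\nu}.$$
The map $\id+Y$ is $2$-Lipschitz. Hence $\Xi_{x,n}(V_x)\ge3c_0/4$ for separated $x$ and all $n$. For separated pairs we also have $|\Xi_y(V_x)|\le c_0/4$ and $|\Xi_x(V_y)|\le c_0/4$. Therefore
$$\|\Xi_{x,n}\|\ge cs^\nu,\qquad\|\Xi_x\wedge\Xi_y\|\ge cs^{2\nu}.$$

The first bound shows that $|\Xi_{x,n}(X')|\le\tau$ with probability $O(\tau s^{-\nu})$. Next, $\Xi_x(X')\Xi_y(X'')-\Xi_x(X'')\Xi_y(X')$ is a component of $\cJ(x)\wedge\cJ(y)$. It is distributed as $\|\Xi_x\wedge\Xi_y\|$ times the determinant of a standard Gaussian $2\times2$ matrix. That determinant has a bounded density, as one sees by conditioning on a column. So the component has modulus at most $\tau$ with probability $O(\tau s^{-2\nu})$. The expectations of the left sides of (T1) and (T2) are thus at most
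$$C\big(s^{d-1}+\tau s^{-2\nu}\big).$$
Taking $s=\tau^{1/(4\nu)}$ and using $d\ge2$, we obtain both conditions.

By Remark \ref{RmRandom}, for each of our products there is $a>0$ such that $\int_{W'}K_a(f_\omega)\,d\omega<\infty$ almost surely on $\mathcal X$. Use polar coordinates $\omega=t\mathbf n$, with $t\in\R$ and $|\mathbf n|=1$. For almost every $(\mathbf X,\mathbf n)$, the field $X=\mathbf n\cdot\mathbf X$ has the following property: near every point of $T$, the function $t^2K_a(f_t)$ is integrable for some $a>0$. For each $\mathbf n$ this field has the law \eqref{Field}. So the property holds for almost every $X$.

For such $X$, Theorem \ref{ThLR} gives linear response at almost every $t\in T$. Moreover,
$$\log(2K_a)\le\log(1+2t^2K_a)+2|\log|t||,$$
and the right side is locally in $L^p$ for every $p<\infty$. The bound \eqref{Max}, which used only Theorem \ref{ThLR} and \eqref{Series}, now shows that $R_\phi\in W^{1,p}_{\rm loc}(T)$.
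\end{proof}

\end{document}
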